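# Outer billiards with a foliated collar

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bialy proved that an outer billiard table is an ellipse if its entire exterior is foliated by invariant curves. Conjecturally, a foliated collar of the table suffices. We prove this conjecture for every $C^2$ table of positive curvature whose collar contains one 3-periodic point, with no symmetry or closeness assumption. We also prove it for every algebraic oval, with an arbitrarily thin collar and a merely continuous foliation. For centrally symmetric tables we answer a question of Bialy and Mironov: a foliation on either side of an invariant curve of 4-periodic points forces an ellipse.

## 1. Introduction

An *oval* is a closed convex $C^2$ curve $\gamma$ of positive curvature, bounding a table $\Gamma$. The outer billiard map $T$ reflects an exterior point in the point where its forward tangent line touches $\gamma$. An *invariant curve* is a $T$-invariant Jordan curve surrounding $\Gamma$.

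An annulus is *foliated* if it is a homeomorphic image of $S^1\times(\text{interval})$ in which each circle is an invariant curve or $\gamma$ itself. A *foliated collar* is such an image of $S^1\times[0,1)$ whose zero leaf is $\gamma$.

The outer version of the Birkhoff conjecture, stated by Tabachnikov [T], says that **an oval with a foliated collar is an ellipse**.

### Previous results

- Bialy [B] proved the conjecture when the whole unbounded exterior is foliated.
- Tabachnikov [T], under a nondegeneracy condition, and Glutsyuk and Shustin [GS], in general, showed that a polynomial first integral forces an ellipse. Glutsyuk [G] treated rational integrals. These hypotheses make both the table and the foliation algebraic.
- For inner billiards, Bialy and Mironov [BM1] proved rigidity of centrally symmetric tables foliated up to a curve of 4-periodic orbits. Baracco, Bernardi and Nardi [BBN] did the same for symplectic billiards. The outer analogue, for either side of that curve, is listed as open in [BM2].
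- Two recent preprints of OpenAI [O] give a proof of the near-boundary conjecture for $C^\infty$ inner billiards. Their theorems do not concern outer billiards and are not used here.

### New results

**Theorem A.** *Let $\gamma$ be an oval with an invariant curve $C$ consisting of 3-periodic points. If the closed annulus between $\gamma$ and $C$ is foliated, then $\gamma$ is an ellipse.*

**Theorem B.** *Let $\gamma$ be a centrally symmetric oval with an invariant curve $C$ consisting of 4-periodic points. If the closed annulus between $\gamma$ and $C$ is foliated, or the closed exterior of $C$ is foliated, then $\gamma$ is an ellipse.*

**Corollary.** *If a foliated collar contains one 3-periodic point, then $\gamma$ is an ellipse. If $\gamma$ is centrally symmetric, one 4-periodic point suffices.*

The vertices of a circumscribed triangle of least area are 3-periodic. So the corollary contains the foliation theorem of [B], and needs only a bounded part of the phase space.

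A *continuation* of a real-analytic oval is a connected Riemann surface $\Sigma$ with a pair of meromorphic functions, again denoted $\gamma$, that near some point parametrizes a complexified arc of the oval. We write $[\cdot,\cdot]$ for the determinant.

**Theorem C.** *Let $\gamma$ be a real-analytic oval with a foliated collar, however thin.*

1. *No continuation of $\gamma$ has a cusp or an inflection point in $\mathbb C^2$. That is, each finite germ is a regular arc with $[\gamma',\gamma'']\ne0$, possibly multiply covered.*
2. *If $\gamma$ lies on an algebraic curve, then $\gamma$ is an ellipse.*

Part 2 allows any degree and any complex singularities. Part 1 also excludes many transcendental tables, for example every table whose support function $h$ continues analytically to a complex zero of $h+h''$.

We do not prove the conjecture in full: thin collars of general smooth tables remain open.

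Theorems A and B are proved in §§2–4. We start from Bialy's Hopf-type inequality and evaluate its nonlocal term exactly on a periodic curve. Theorem C is proved in §§5–8. A collar forces a formal first integral to converge, the convergence propagates to every complex branch, and it fails at branches that do not resemble a conic.

## 2. A monotone functional

Put the origin at the Santaló point of $\Gamma$, which is the centre if $\Gamma$ is symmetric. Parametrize $\gamma$ so that $[\gamma,\gamma']=1$. Then $\gamma''=-k\gamma$ with $k>0$, and $\gamma'$ traces the boundary of the polar body $\Gamma^\circ$, rotated by a right angle. Hence $\oint dt=2|\Gamma|$ and $\oint k\,dt=2|\Gamma^\circ|$. The Cauchy–Schwarz and Blaschke–Santaló inequalities [S] give
$$L:=\oint\sqrt k\,dt\ \le\ M:=2\sqrt{|\Gamma||\Gamma^\circ|}\ \le\ 2\pi,\tag{1}$$
and $M=2\pi$ only for ellipses.

Set $P_\pm=\gamma(t)\pm\tau\gamma'(t)$ for $\tau>0$. Then $T(P_-)=P_+$, and the area element is $k\tau\,dt\,d\tau$. The map $T$ is an area-preserving twist map. By Birkhoff's theorem [MF], every invariant curve $C$ is a Lipschitz graph $\tau=\tau(t)$, and $T$ acts on it by an orientation-preserving bi-Lipschitz map.

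Identify the plane with $\mathbb C$ and put $\Lambda=\log(P_+/P_-)$, with $0<\operatorname{Im}\Lambda<\pi$. Define
$$S(C)=-\operatorname{Re}\oint\Lambda\,d\log\gamma',\qquad W(C)=2\oint\sqrt k\,\arctan(\tau\sqrt k)\,dt-S(C),$$
and $W(\gamma)=0$. The next statement is the inequality of [B], rewritten for an annulus.

**Proposition 1.** *If the annulus with inner boundary $C_1$ and outer boundary $C_2$ is foliated, then $W(C_1)\le W(C_2)$.*

*Proof.* The parameters $(t_b,t_f)$ of the backward and forward tangency points of $P$ form a $C^1$ chart. In this chart each leaf is the graph of an increasing function. Its upper right Dini derivative defines a Borel field of rays. The field is $DT$-invariant, because $T$ preserves the oriented leaves and the orientation of the plane.

Each ray contains a unique convex combination $v(P)$ of $\gamma'(t_b)$ and $\gamma'(t_f)$. Thus $[P,v]=1$, and $\omega(P)=\operatorname{Re}(v/P)$ is bounded.

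In the coordinates $(t,\tau)$ the ray is not vertical, since $\partial_\tau P_\pm=\pm\gamma'$ have determinants of opposite signs with $P_\pm$. Write its direction as $(1,p)$. The corresponding derivatives of $P_\pm$ are
$$\beta_\pm\gamma'\mp\tau kP_\pm,\qquad \beta_\pm=1+\tau^2k\pm p>0.$$
With $w=\gamma'/\gamma$ we obtain
$$\omega(P_\pm)=\operatorname{Re}\frac{w}{1\pm\tau w}\mp\frac{\tau k}{\beta_\pm}.$$
Since $1/\beta_++1/\beta_-\ge2/(1+\tau^2k)$,
$$k\tau\,\bigl(\omega(P_+)-\omega(P_-)\bigr)\le\frac{2k}{1+\tau^2k}-\operatorname{Re}\frac{2k}{1-\tau^2w^2}.$$
The left side integrates to zero over the annulus, because $T$ preserves area. The right side is the $\tau$-derivative of $2\sqrt k\arctan(\tau\sqrt k)-\operatorname{Re}(k\Lambda/w)$. Finally, $k\,dt/w=-d\log\gamma'$. ∎

## 3. Proof of Theorem A

We show, without using a foliation, that every invariant curve $C$ of 3-periodic points satisfies
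$$W(C)\le\tfrac{2\pi}{3}(M-2\pi).\tag{2}$$
Proposition 1 gives $W(C)\ge0$, so (1) and (2) prove the theorem.

### The moving triangle

Let $A_1,A_2,A_3$ be the periodic triangle, ordered counterclockwise and moving once around $C$. Indices are taken modulo 3. Put
$$X_i=\tfrac12(A_{i+1}+A_{i+2})=\gamma(t_i),\qquad V_i=\tfrac12(A_{i+2}-A_{i+1})=\tau_i\gamma'(t_i).$$
Then $V_i=X_{i+1}-X_{i+2}$ and $\tau_i=[X_i,V_i]=\frac12[A_{i+1},A_{i+2}]$. The number $D=[V_i,V_{i+1}]$ does not depend on $i$, and $\sum\tau_i=2D$.

Introduce the nonnegative forms $\alpha_i=dt_i/\tau_i$, so that $dX_i=\alpha_iV_i$. Differentiation gives
$$dV_1=\alpha_2V_2-\alpha_3V_3,\qquad d\tau_1=(D-\tau_3)\alpha_3-(D-\tau_2)\alpha_2,$$
and cyclically. Summing shows that $D$ is constant. The quantities $W,L,M$ are invariant under dilations, so we may assume $D=1$. Since $[V_i,dV_i]=\tau_i^2k(t_i)\,dt_i$, we have
$$\sum\tau_i=2,\qquad k(t_1)\,dt_1=\frac{\alpha_2+\alpha_3}{\tau_1^2},\qquad d\tau_1=(1-\tau_3)\alpha_3-(1-\tau_2)\alpha_2.\tag{3}$$

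**Lemma 2.** *With $\sum$ denoting the cyclic sum,*
$$3S(C)=4\pi^2-\frac12\oint\sum(1-\tau_1)\left(\frac{\log(\tau_1/\tau_3)}{\tau_2}+\frac{\log(\tau_1/\tau_2)}{\tau_3}\right)\alpha_1 .$$

*Proof.* Let $\Lambda_i=\log(A_{i+2}/A_{i+1})$, so that $\sum\Lambda_i=2\pi i$. Put
$$x=\Lambda_3,\quad y=\Lambda_3+\Lambda_1,\quad \xi=\log(\tau_2/\tau_1),\quad \eta=\log(\tau_3/\tau_1).$$
Thus $x$ and $y$ are periodic logarithms of $A_2/A_1$ and $A_3/A_1$.

We use Cauchy's theorem twice. First, $V_i/A_{i+1}=(e^{\Lambda_i}-1)/2$ is a nonvanishing holomorphic function of $\Lambda_i$ in a strip. Hence $\oint\Lambda_i\,d\log V_i=\oint\Lambda_i\,d\log A_{i+1}$. Since $A_1$ winds once around the origin,
$$\sum\oint\Lambda_i\,d\log V_i=-4\pi^2-\oint x\,dy,\qquad \sum\oint\Lambda_i\,d\log\tau_i=\oint(x\,d\eta+\xi\,dy).$$

Second, $\sum\tau_iA_i=0$, so $1+e^{x+\xi}+e^{y+\eta}=0$. Therefore $y+\eta$ is a holomorphic function of $x+\xi$ in the strip $0<\operatorname{Im}<\pi$, and $\oint(x+\xi)\,d(y+\eta)=0$.

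As $\gamma'(t_i)=V_i/\tau_i$, these identities give
$$3S=4\pi^2-\oint\xi\,d\eta=4\pi^2-\frac12\oint\sum\log\frac{\tau_3}{\tau_2}\,\frac{d\tau_1}{\tau_1}.$$
Now substitute (3) and collect the coefficient of each $\alpha_i$. ∎

**Lemma 3.** *If $a,b,c>0$ and $a+b+c=2$, then*
$$E:=b+c+(1-a)\Bigl(b\log\frac ab+c\log\frac ac\Bigr)\le\sqrt{3a(b^2+c^2)}.$$

*Proof.* It suffices to show $E\le(2-a)\sqrt{3a/2}$. If $a\ge1$, both logarithms are positive and $E\le2-a$. If $a<1$, the bound $\log s\le s-1$ gives $E\le a(4-3a)$. The claim then follows from
$$3(2-a)^2-2a(4-3a)^2=(2-3a)^2(3-2a)\ge0.\qquad∎$$

### Proof of (2)

By concavity, $\arctan s\le\pi/3+(s-\sqrt3)/4$ for $s\ge0$. Hence
$$W\le\Bigl(\frac{2\pi}3-\frac{\sqrt3}2\Bigr)L+\frac12\oint\tau k\,dt-S.$$
By (3), $3\oint\tau k\,dt=\oint\sum(\tau_2^{-1}+\tau_3^{-1})\alpha_1$. Lemmas 2 and 3 therefore give
$$3\Bigl(\frac12\oint\tau k\,dt-S\Bigr)\le-4\pi^2+\frac{\sqrt3}2\oint\sum\sqrt{\tau_1(\tau_2^{-2}+\tau_3^{-2})}\;\alpha_1 .$$
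We have $\oint\sum\tau_1\alpha_1=6|\Gamma|$ and $\oint\sum(\tau_2^{-2}+\tau_3^{-2})\alpha_1=6|\Gamma^\circ|$. By Cauchy–Schwarz, the last integral is at most $3M$. Together with $L\le M$, this proves (2). ∎

## 4. Proofs of Theorem B and the Corollary

*Proof of Theorem B.* First, $C=-C$. Indeed, the maximum and the minimum of these two graphs are invariant curves of 4-periodic points, with rotation number $1/4$. By the twist property, their circle maps are ordered, strictly wherever the graphs differ. The same then holds for the fourth iterates, which are equal. So the graphs coincide.

On $C$, the map $-T^2$ has finite order and rotation number zero, so it is the identity.

Write $X=\gamma(t_1)$ and $V=\tau\gamma'(t_1)$ for one side of the periodic parallelogram. The next side has midpoint $V$, half-vector $-X$, the same value of $\tau$, and $\Lambda_2=i\pi-\Lambda_1$. Since $V/X=\tanh(\Lambda_1/2)$, Cauchy's theorem gives
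$$2S=-\operatorname{Re}\oint\bigl(\Lambda_1\,d\log(V/X)+i\pi\,d\log(X/\tau)\bigr)=2\pi^2.$$

Put $k_i=k(t_i)$. Then $dt_2=[V,dV]=\tau^2k_1dt_1$ and likewise $dt_1=\tau^2k_2dt_2$. Thus $\sqrt{k_1}\,dt_1=\sqrt{k_2}\,dt_2$, and the two angles $\arctan(\tau\sqrt{k_i})$ add up to $\pi/2$. Consequently
$$W(C)=\tfrac\pi2(L-2\pi).$$

If the inner annulus is foliated, then $W(C)\ge0$. If the exterior is foliated, let a leaf tend to infinity. Then $\Lambda\to i\pi$ uniformly, so $W\to\pi(L-2\pi)$, and this limit is at least $W(C)$. In both cases $L\ge2\pi$, and (1) applies. ∎

*Proof of the Corollary.* The leaves carry lifted circle maps $\varphi_b$, continuous and strictly increasing in the leaf parameter $b$. Suppose that the leaf $b_0\in(0,1)$ has a $q$-periodic point, where $q=3$ or $4$. Let $d_b=\varphi_b^q-\mathrm{id}-2|\Gamma|$, so that $d_{b_0}$ has a zero.

If $d_{b_0}\not\equiv0$, then $d_b$ takes both signs for all $b$ in an interval adjacent to $b_0$. On these leaves, the points with $d_b\ne0$ are not recurrent. They form a nonempty open subset of an invariant annulus of finite area, contradicting Poincaré recurrence. So the whole leaf is periodic, and Theorem A or B applies. ∎

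## 5. A formal integral and its convergence

Let $\gamma(x)$ be any holomorphic arc with $J=[\gamma',\gamma'']\neq0$. The equation
$$\gamma(x)+y\gamma'(x)=\gamma(x_1)-y_1\gamma'(x_1)\tag{4}$$
defines the billiard map near $y=0$:
$$F(x,y)=(x_1,y_1)=\bigl(x+2y+O(y^2),\ y+O(y^2)\bigr).$$
This map is holomorphic, because
$$y=\frac{[\gamma(x_1)-\gamma(x),\gamma'(x_1)]}{[\gamma'(x),\gamma'(x_1)]}=\frac{x_1-x}2+\cdots.$$
It preserves $\Omega=Jy\,dx\wedge dy$, and $(x,y)\mapsto(x,-y)$ conjugates it to its inverse.

The operator $F^*-1$ raises the order in $y$. So $\log F^*$ is a formal vector field $\xi=a\,\partial_x+b\,\partial_y$, with $a=2y+\cdots$ odd in $y$. Its flow has coefficients polynomial in time and preserves $\Omega$ at integer times, hence at all times. Thus $\iota_\xi\Omega=dH$, where
$$H=JK,\qquad K=\int_0^y y\,a\,dy=\tfrac23y^3+\cdots .$$
This is the interpolating Hamiltonian, as in [MM]. It is odd in $y$, satisfies $H\circ F=H$, and is independent of the parametrization. The series $K$ is affinely invariant. Each of its coefficients is a universal polynomial in $1/J$ and the derivatives of $\gamma$.

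We say that $H$ *converges at $x_0$* if it defines a holomorphic function near $(x_0,0)$.

**Proposition 4.** *If a real-analytic oval has a foliated collar, then $H$ converges at every point of the oval.*

We use a Newton scheme with division at the resonances. A scheme of this kind is used for inner billiards in [O].

*Proof.* **Initial coordinates.** Let $x\in\mathbb R/2\pi\mathbb Z$. A high truncation of $H$ generates an analytic flow whose time-one map agrees with $F$ to high order. The cube root of the truncation is a coordinate transverse to $y=0$. Parametrize its level circles proportionally to time, and use the frequency as the second coordinate. For any prescribed $N$, this gives real-analytic coordinates in which
$$F=F_0+O(y^N),\qquad F_0(x,y)=(x+y,y).$$

In the original coordinates, the leaves and their mirror images are graphs on which $F$ preserves order. For fixed $j$, the maps $F^{\pm j}$ are $C^1$-close to $(x\pm2jy,y)$ near $y=0$. So leaves near $y=0$ have Lipschitz constant $O(1/j)$. Thus the Lipschitz constants tend to zero at $y=0$, and this remains true in the new coordinates.

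It follows that, in these coordinates and in any coordinates $C^1$-close to them:

**(P)** If a real point $z$ near $y=0$ and its image $F^n(z)$ have the same $x$-coordinate, then $F^n(z)=z$ and $\det DF^n(z)=1$.

The determinant condition follows from the invariance of $\Omega$, and is immediate on the circle of fixed points.

**The inductive step.** Let
$$D(r)=\{|\operatorname{Im}x|<r,\ |\operatorname{Im}(x+y)|<r,\ |y|<r\}.$$
Fix a small $r_0$ and let $r_0/2\le r\le r_0$. Suppose that a real-analytic change of coordinates, $r_0^2$-close to the identity in $C^1$ on $\{|\operatorname{Im}x|,|y|<r\}$, gives $F=F_0+(f,g)$ with $|f|,|g|\le\varepsilon$ on $D(r)$.

Put $\delta=\varepsilon^\theta$ and assume $\delta\ll r_0$. Write $A\lesssim B$ for $|A|\le C\delta^{-c}B$, where the exponent $c$ is absolute. Choose the absolute constant $\theta>0$ so small that all these losses are below $\varepsilon^{-1/4}$ for small $\varepsilon$. We will reduce the error to $\varepsilon^{3/2}$ on $D(r-5\delta)$.

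*Resonances.* Let $f_n(y),g_n(y)$ be the Fourier coefficients in $x$. Put $E=e^{-|n|(r-\delta)}$ and $m(y)=\max(1,|e^{iny}|)$. Shifting contours gives $|f_n|,|g_n|\le\varepsilon e^{-|n|r}m$. So the modes $|n|>\delta^{-2}$ contribute at most $\varepsilon^2$ on $D(r-\delta)$.

Let $0<|n|\le\delta^{-2}$, and let $\omega\in\frac{2\pi}{n}\mathbb Z$ with $|\omega|<r-\delta$. For $|\operatorname{Im}x|<r-\delta$ and $|y-\omega|<\delta^4$, the first $|n|$ iterates are defined and differ from those of $F_0$ by $\lesssim\varepsilon$. By Rouché's theorem, the equation $x_{|n|}=x+|n|\omega$ has a unique solution $y(x)$. This solution is holomorphic, real for real $x$, and satisfies $y(x)-\omega\lesssim\varepsilon$.

The conclusions of (P) hold along this graph for real $x$, hence throughout the strip. Expanding them to first order gives
$$\sum_{j=0}^{|n|-1}g(x+j\omega,\omega)\lesssim\varepsilon^2,\qquad \sum_{j=0}^{|n|-1}(f_x+g_y-g_x)(x+j\omega,\omega)\lesssim\varepsilon^2 .$$
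Taking the $n$-th Fourier coefficient,
$$g_n(\omega)\lesssim\varepsilon^2E,\qquad inf_n(\omega)+g_n'(\omega)\lesssim\varepsilon^2E.\tag{5}$$

*Division.* Put $e_n=e^{iny}-1$. Suppose that $\phi\lesssim\varepsilon Em$ on $|y|<\varrho$, and that $\phi(\omega)\lesssim\varepsilon^2E$ at the zeros $\omega$ of $e_n$ in this disc. Set
$$R(y)=\sum_\omega\phi(\omega)\frac{e_n(y)}{in(y-\omega)}.$$
Each fraction equals $\int_0^1e^{ins(y-\omega)}ds$, so $R,R'\lesssim\varepsilon^2Em$. The quotient $(\phi-R)/e_n$ is holomorphic, and is $\lesssim\varepsilon E$ on $|y|<\varrho-\delta$. Indeed, $|e_n|\ge\mathrm{const}\cdot\delta m$ outside the discs of radius $\delta/(2|n|)$ about the zeros of $e_n$, and the maximum principle applies inside them.

Apply this first to write $g_n=e_nb_n+R_n$. Differentiating at $\omega$ and using (5) gives $(f_n+b_n)(\omega)\lesssim\varepsilon^2E$. Apply it again to write $f_n+b_n=e_na_n+\widetilde R_n$. Define
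$$\Phi=\mathrm{id}+\Bigl(\sum a_ne^{inx},\ -f_0+\sum b_ne^{inx}\Bigr),$$
with sums over $0<|n|\le\delta^{-2}$.

The map $\Phi$ is real, and $\Phi-\mathrm{id}\lesssim\varepsilon$ on $\{|\operatorname{Im}x|,|y|<r-3\delta\}$. Since $Em|e^{inx}|\le1$ on $D(r-\delta)$, the remainders sum to $\lesssim\varepsilon^2$. Hence
$$\Phi^{-1}F\Phi-F_0-(0,g_0(y))\lesssim\varepsilon^2\quad\text{on }D(r-4\delta).\tag{6}$$

*The mean term.* Let $\lambda$ be a primitive of $\Omega$. The closed form $F^*\lambda-\lambda$ is exact, since $F$ fixes a circle pointwise. In the new coordinates, let $A(y)$ be the integral of $\lambda$ over the circle at height $y$. Exactness and (6) give $A(y+g_0(y))-A(y)\lesssim\varepsilon^2$.

On the other hand, $A'(y)=c_0y+O(r_0^2)$ with a fixed $c_0\ne0$, because $\Omega$ vanishes simply along the fixed circle. So $g_0\lesssim\varepsilon^2$ on $|y|=r-5\delta$, and hence inside this circle. This completes the step.

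**Iteration.** Choose $N$ with $N\theta>10$, and then $r_0$ small. We start with $\varepsilon_0=O(r_0^N)$ and take $\varepsilon_{j+1}=\varepsilon_j^{3/2}$. Then $\sum\delta_j\ll r_0$, and the composed changes of coordinates converge and stay $r_0^2$-close to the identity in $C^1$. Their limit conjugates $F$ to $F_0$. Thus $\xi$ is analytically conjugate to $y\,\partial_x$, and $H$ converges. ∎

## 6. Convergence propagates

**Lemma 5.** *Let $\Sigma$ be a continuation of $\gamma$, and let $\Sigma^\circ$ be the set where $\gamma$ is finite and $J\neq0$. If $H$ converges at one point of $\Sigma^\circ$, it converges at every point of $\Sigma^\circ$.*

*Proof.* Use a local parameter with $J=1$. Then $H=\frac23y^3+O(y^5)$, and its invariance gives $y_1=y+O(y^3)$. Since $\Sigma^\circ$ is connected, it suffices to prove the following: if the parameter is defined for $|x|<3\varrho$ and $H$ converges at $0$, then $H$ converges at every point of $|x|<\varrho$.

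Let $H$ converge for $|x|,|y|<\eta$, where $\eta<\varrho$, and fix $r\ll\eta$. For $|a|\le\varrho$ and $|y|=r$, the point
$$x=a+\bar a\,y^2/r^2=2\operatorname{Re}(a\bar y/r)\;y/r$$
is a real multiple of $y$, of modulus at most $2\varrho$. For $|n|=O(1/r)$ we have $x_n=x+2ny+O(r)$, as long as the orbit stays in $|x|\le 5\varrho/2$. So some forward or backward iterate has $|x_n|<\eta/2$.

Define $\widetilde H=H\circ F^n$ near $(x,y)$. This does not depend on the choice of $n$, since the iterates between two admissible choices stay in $|x|<\eta$.

Thus $\widetilde H(a+a'y^2/r^2,y)$ is holomorphic for $y$ near the circle $|y|=r$ and $(a,a')$ in a connected neighbourhood of $\{(a,\bar a):|a|\le\varrho\}$. For small $(a,a')$, its Laurent series in $y$ is the series $H(a+a'y^2/r^2,y)$. By the identity theorem, applied to each coefficient, the same holds for all $(a,a')$.

This series therefore converges. Fixing $a'$ and undoing the substitution shows that $H$ converges at $a$. ∎

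At any point of $\Sigma$, an affine change of coordinates gives
$$\gamma(t)=\bigl(t^p(1+O(t)),\ t^q(1+O(t))\bigr),$$
with nonzero integers $p<q$. We call $(p,q)$ the *type* of the point. Monomial models of branches also appear in [GS].

**Lemma 6.** *Suppose that $H$ converges on $\Sigma^\circ$. At a point of type $(p,q)$, use the parameter $x=\log t$. Then $K$ is holomorphic in $(t,y)$ near $(0,0)$, and $K|_{t=0}$ is the series $K$ of the curve $(e^{px},e^{qx})$.*

*Proof.* The curve $d\mapsto\operatorname{diag}(t^{-p},t^{-q})\,\gamma(te^d)$ depends holomorphically on $t$. At $t=0$ it is $(e^{pd},e^{qd})$, which has $J\ne0$. So all coefficients of $K$ are holomorphic on a fixed disc $|t|\le t_0$, with the stated values at $0$. By compactness, the coefficient of $y^n$ is bounded by $C^n$ on $|t|=t_0$. The maximum principle gives the same bound inside. ∎

## 7. Monomial curves

**Proposition 7.** *Let $p,q$ be distinct nonzero real numbers. If the series $K(y)$ of the curve $(e^{px},e^{qx})$ converges, then $q/p\in\{-1,2,\tfrac12\}$.*

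*Proof.* Assume $p+q\ne0$. After rescaling $x$ and possibly exchanging the coordinates, we have $p=\pm1$ and $q=\mu>1$. We must show that $p=1$ and $\mu=2$.

Equation (4) reads
$$e^{p(x_1-x)}=\frac{1+py}{1-py_1},\qquad e^{\mu(x_1-x)}=\frac{1+\mu y}{1-\mu y_1}.\tag{7}$$
Hence $y_1=f(y)=y-\nu y^2+\cdots$, where $\nu=\frac23(\mu+p)>0$, and
$$\zeta(-f(y))=\zeta(y),\qquad \zeta(y)=(1+\mu y)(1+py)^{-p\mu}.$$

The form $\Omega$ is a constant multiple of $dH\wedge y\,dy/K$. So $f$ preserves $y\,dy/K$, which has no residue because $K$ is odd. Integrating this form and inverting gives a real odd function $u$, holomorphic and injective near infinity, with
$$u(z+1)=f(u(z)),\qquad u(z)=\frac1{\nu z}+O(z^{-3}).\tag{8}$$

**Step 1: the global map $f$.** We have
$$(\log\zeta)'=\frac{\mu(p-\mu)y}{(1+\mu y)(1+py)}.$$
Tracing the real axis shows that $\log\zeta$ is the Schwarz–Christoffel map of the upper half-plane $\mathbb H$ onto the strip $-B<\operatorname{Im}<\pi$, slit along $(-\infty,0]$. The boundary correspondence is as follows.

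| | $B$ | upper edge | slit | lower edge |
|---|---|---|---|---|
| $p=1$ | $\pi(\mu-1)$ | $(-1,-1/\mu)$ | $(-1/\mu,\infty)$ | $(-\infty,-1)$ |
| $p=-1$ | $\pi\mu$ | $(-\infty,-1/\mu)$ | $(-1/\mu,1)$ | $(1,\infty)$ |

Let $U_1\subset\mathbb H$ be the Jordan domain where $|\operatorname{Im}\log\zeta|<\min(\pi,B)$. Let $U_2$ be its image under $y\mapsto-\bar y$. Conjugation of $\log\zeta$ induces an anticonformal involution of $U_1$. Composing it with $y\mapsto-\bar y$ gives a conformal map $f:U_1\to U_2$. This map continues the germ $f$ and extends to a homeomorphism of the closures in the sphere.

Put $e=\infty$ if $p=1$, and $e=1$ if $p=-1$. We use three facts.

- The sets $f(\partial U_1\cap\mathbb H)$ and $f^{-1}(\partial U_2\cap\mathbb H)$ are real.
- The map $f$ sends $[0,e]$ onto $[0,1/\mu]$, and all orbits there tend to $0$. Indeed, $f(y)<y$, since $\log(\zeta(y)/\zeta(-y))=2\operatorname{artanh}\mu y-2\mu\operatorname{artanh}y>0$ for $0<y<1/\mu$. Symmetrically, $f^{-1}$ maps $[-e,0]$ into itself.
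- The points of $\overline U_1\cap\overline U_2$ on the extended real line lie in $[-e,e]\cup\{\infty\}$. For $p=-1$, the point $\infty$ is fixed.

**Step 2: extension of $u$.** We claim that $u$ extends holomorphically to the lower half-plane, with values in $U_1\cap U_2$, and is continuous and injective on the closed half-plane.

Let $c\ge0$ be least such that $u$ has an extension with these values to $\operatorname{Im}z<-c$. The formula $u(z)=f^{-n}(u(z+n))$, with $n$ large, gives continuity and injectivity on the closure.

Suppose $c>0$ and $\operatorname{Im}z=-c$. Then $u(z\pm n)\in\mathbb H$ for large $n$. By the second and third facts, every $u(z+n)$ lies in $\mathbb H$. By the first, every $u(z+n)$ lies in $U_1\cap U_2$. So the same formula extends $u$ past $z$. As $u$ is already defined near infinity, compactness contradicts the minimality of $c$. This proves the claim.

The second fact now shows that every point of $(0,e]$ is a value of $u$ on the real axis. Thus $(0,e]\subset\overline U_2$, that is, $[-e,0)\subset\overline U_1$. For $p=1$, the table forces $B=\pi$, so $\mu=2$.

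It remains to exclude $p=-1$, which we assume from now on. Then $\zeta(y)=(1+\mu y)(1-y)^\mu$.

**Step 3: an orbit joins $-1$ to $1$.** Let $u(z_1)=1$. We have $u(-\bar z)=-\overline{u(z)}$. Hence $u$ maps $[z_1,\infty)$ onto $(0,1]$, maps $(-\infty,-z_1]$ onto $[-1,0)$, and maps $(-z_1,z_1)$ into $\mathbb H$. At real points with $|z|>z_1$, it is holomorphic and $u'\neq0$. Put
$$Z(z)=\zeta\bigl(u(z-\tfrac12)\bigr)=\zeta\bigl(-u(z+\tfrac12)\bigr).$$
The second expression shows that $Z$ is real-analytic for $z>z_1-\frac12$, with a simple zero at $z_*=z_1+\frac12$. The first then gives
$$1-u(z_1+\delta)\asymp\delta^{1/\mu}\qquad(\delta\downarrow0).\tag{9}$$

Let $n$ be the least integer with $z_1-n\le-z_1$. The map $f^{-1}$ extends biholomorphically near $1$ and near each point of $\overline U_2\cap\mathbb H$. So $u(z-n)=G(u(z))$ near $z_1$, with $G$ biholomorphic near $1$. By (9), $u$ is not holomorphic at $z_1-n$. Therefore $z_1-n=-z_1$ and $G(1)=-1$.

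**Step 4: $\mu$ is an integer.** The function $Z$ is injective on the lower half-plane and satisfies $Z(-\bar z)=\overline{Z(z)}$. So it is real there only on the imaginary axis. Near infinity it is even, with $Z=1-Cz^{-2}+\cdots$ and $C>0$.

As a function of $z^2$, it therefore maps $\mathbb H$ into $\mathbb H$. The Nevanlinna representation gives
$$Z(z)=1-\int\frac{d\rho(s)}{z^2-s},$$
where $\rho$ is a nonzero positive measure on $[0,(z_1-\frac12)^2]$. In particular, $Z''(z_*)<0$.

For $y=u(z_1+\delta)$, Step 3 and the symmetry of $Z$ give
$$\left|\frac{Z(z_*-\delta)}{Z(z_*+\delta)}\right|=\left|\frac{\zeta(-G(y))}{\zeta(y)}\right|=\left|\frac{1+G(y)}{1-y}\right|^\mu\frac{|1-\mu G(y)|}{1+\mu y}.$$
The right side is real-analytic at $y=1$. The left side is $1+c_1\delta+O(\delta^2)$ with $c_1\neq0$, and $\delta\asymp(1-y)^\mu$. Thus $\mu$ is the order of a zero of an analytic function, so it is an integer.

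**Step 5: an angle sum.** For $y\in\mathbb H$, let $\psi(y)=\arg\frac{1+\mu y}{1-\mu y}\in(0,\pi)$. The invariance of $H$ says that $e^{(\mu-1)(x_1-x)}=K(y)/K(y_1)$. For $\operatorname{Im}z\ll0$, the argument of $K(u(z+j))$ goes from $3\pi$ to $0$ as $j$ goes from $-\infty$ to $\infty$. Summing the arguments in the second equation of (7) gives
$$\sum_{j\in\mathbb Z}\psi(u(z+j))=\frac{3\pi\mu}{\mu-1}.$$
The terms are locally $O(j^{-2})$, uniformly up to the real axis. The sum is harmonic, so the identity holds on the whole lower half-plane.

Pass to the boundary point $z=z_1+\delta$ and let $\delta\downarrow0$. The terms $j=0,-n,-n-1$ each tend to $\pi$. The terms with $j>0$ or $j<-n-1$ vanish. Writing $v_j=u(z_1-j)\in\mathbb H$ for $0<j<n$, we obtain
$$\sum_{j=1}^{n-1}\psi(v_j)=\frac{3\pi}{\mu-1}.\tag{10}$$
In particular, $n\ge2$.

**Step 6: the contradiction.** We show that $|\mu v_j|>1+\sqrt2$ for all $j$. By symmetry we may take $j\le n/2$. Then $\operatorname{Re}v_j\ge0$, because injectivity implies that $u(z)$ is imaginary only for imaginary $z$.

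We have $\zeta(v_1)=\zeta(-1)=-(\mu-1)2^\mu$ and $\zeta(v_{j+1})=\zeta(-v_j)$. For $\operatorname{Re}y\ge0$:

- If $|y|\le r$, then $|\zeta(y)|\le(1+\mu r)(1+r^2)^{\mu/2}$.
- If $|y|\ge1$, then $|\zeta(-y)|\ge|\zeta(y)|$, since $\bigl|\frac{1+y}{1-y}\bigr|\ge\bigl|\frac{1+\mu y}{1-\mu y}\bigr|\ge1$.

For $\mu\ge3$ we have $(\mu-1)2^\mu>(1+\mu)2^{\mu/2}$, so induction gives $|v_j|>1$.

For $\mu=2$ we find $v_1=(5+i\sqrt{15})/4$ and $|\zeta(-v_1)|=6\sqrt6$. The first bound, with $r=5/4$, is less than $9$. So induction gives $|v_j|>5/4$.

In both cases $|\mu v_j|>1+\sqrt2$, and therefore
$$0<\pi-\psi(v_j)=\arctan\frac{2\operatorname{Im}(\mu v_j)}{|\mu v_j|^2-1}<\frac\pi4.$$
Now (10) gives $3<(n-1)(\mu-1)<4$, which is impossible for integers. ∎

## 8. Proof of Theorem C

By Proposition 4, Lemmas 5 and 6, and Proposition 7, every point of a continuation has type
$$(m,2m),\qquad(-m,m),\qquad\text{or}\qquad(-2m,-m),\qquad m\ge1.$$

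### Part 1

A finite point has type $(m,2m)$. Choose the parameter so that $\gamma=(t^m,\,t^{2m}+\cdots)$. We must show that all exponents in the second coordinate are divisible by $m$. Suppose not, and let $n$ be the first exponent that is not. Put $r=n-2m$ and $\lambda=n/m\notin\mathbb Z$.

The Taylor coefficients of the rescaled curve in Lemma 6 lie in the ring $\mathbb C\{t^m\}+t^r\mathbb C\{t\}$. Keeping only the coefficients of $t^0$ and $t^r$ is a homomorphism from this ring to $\mathbb C[\epsilon]/(\epsilon^2)$. Hence the $t^r$-coefficient of $K$ is, up to a nonzero factor and a rescaling of $y$, the first variation of $K$ for the curves $(s,\ s^2+\epsilon s^\lambda)$. By Lemma 6, this first variation converges.

Use $s$ as the parameter on these curves. By homogeneity,
$$H=\tfrac43y^3+\epsilon H_1+O(\epsilon^2),$$
where $H_1$ is $s^{\lambda+1}$ times a convergent series in $y/s$.

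For any graph $(s,\varphi(s))$, equation (4) gives, with $h=s_1-s$,
$$y_1-y=\frac{2(\varphi(s+h)-\varphi(s))-h(\varphi'(s+h)+\varphi'(s))}{\varphi'(s+h)-\varphi'(s)}.$$
Take $y=\frac12$, so that $h=1+O(\epsilon)$, and take $s$ large. To first order in $\epsilon$, the equation $H\circ F=H$ says that
$$g(s)=H_1(s,\tfrac12)+s^\lambda-\tfrac\lambda2s^{\lambda-1}$$
satisfies $g(s+1)-g(s)=\lambda s^{\lambda-1}$.

Since $\lambda\notin\mathbb Z$, this equation has exactly one solution in $s^{\lambda+1}\mathbb C[[1/s]]$. It is the Euler–Maclaurin series
$$\sum_{j\ge0}\binom\lambda jB_j\,s^{\lambda-j}.$$
This series diverges, because $|B_{2j}|\sim2(2j)!/(2\pi)^{2j}$ and $\bigl|\binom\lambda j\bigr|\asymp j^{-\lambda-1}$. This contradicts the convergence of $H_1$.

### Part 2

Let $\Sigma$ be the compact normalization of the irreducible algebraic curve containing $\gamma$, and let $g$ be its genus. The cubic differential $[\gamma',\gamma'']\,dt^3$ has order $p+q-3$ at a point of type $(p,q)$.

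By Part 1, it has no zeros or poles at finite points. At points at infinity its order is $-3$ or $-3m-3$. The orders add up to $6g-6$. Therefore $g=0$, and only two cases remain.

In the first case there is one point at infinity, of type $(-2,-1)$. Then $\gamma$ is parametrized by polynomials of degree at most 2, so it is a conic.

In the second case there are two points at infinity, $z=0$ and $z=\infty$, of types $(-m,m)$ and $(-m',m')$. With $x=\log z$, the determinant $[\gamma_x,\gamma_{xx}]$ is a nonzero constant. Hence $\gamma_{xxx}=\kappa\gamma_x$, where $\kappa$ is a constant multiple of $[\gamma_{xxx},\gamma_{xx}]$. This function is holomorphic on $\mathbb C^*$ and bounded at both ends, so it is constant, equal to $m^2$. Thus $\gamma=c_0+c_1z^m+c_2z^{-m}$, which is again a conic.

A conic containing an oval is an ellipse. ∎

## References

[B] M. Bialy, *Integrable outer billiards and rigidity*, J. Mod. Dyn. 20 (2024); arXiv:2306.12494.

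[BBN] L. Baracco, O. Bernardi, A. Nardi, *Bialy–Mironov type rigidity for centrally symmetric symplectic billiards*, arXiv:2402.19154.

[BM1] M. Bialy, A. E. Mironov, *The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables*, Ann. of Math. 196 (2022).

[BM2] M. Bialy, A. E. Mironov, *Integrable billiards and related topics*, arXiv:2510.03790.

[G] A. Glutsyuk, *On rationally integrable planar dual and projective billiards*, arXiv:2112.07056.

[GS] A. Glutsyuk, E. Shustin, *On polynomially integrable planar outer billiards and curves with symmetry property*, Math. Ann. 372 (2018); arXiv:1607.07593.

[MF] J. Mather, G. Forni, *Action minimizing orbits in Hamiltonian systems*, Lecture Notes in Math. 1589, Springer, 1994.

[MM] S. Marvizi, R. Melrose, *Spectral invariants of convex planar regions*, J. Differential Geom. 17 (1982).

[O] OpenAI, *Rigidity of smooth billiards with a continuous caustic collar* and *Continuous phase foliations create analytic caustic collars*, preprints, September 2026, github.com/openai/math.

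[S] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

[T] S. Tabachnikov, *On algebraically integrable outer billiards*, Pacific J. Math. 235 (2008); arXiv:0708.0255.
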